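\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\E}{\mathscr{E}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\h}{\textnormal{h}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
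\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}

\title{Witt differentials and rational points on varieties of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020\,\emph{Mathematics Subject Classification}. 14F30, 14J45 (primary); 14G15, 14G17 (secondary)}

\begin{document}

\begin{abstract}
For a variety of Fano type over a perfect field of characteristic $p>0$ we prove that every quasi-resolution has trivial rational Witt vector cohomology and carries no rational Witt differentials of positive degree. It follows that varieties of Fano type over finite fields have rational points. The main step is to show that every positive-dimensional variety dominated by a variety of Fano type is uniruled. The dimension and $p$ are arbitrary, and resolution of singularities is not assumed.
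\end{abstract}

\maketitle

\section{Introduction}

An old principle of birational geometry says that a variety with enough rational curves has no differential forms. Over the complex numbers it applies to Fano manifolds \cite{Cam92,KMM92}. It also applies to the singular Fano varieties of the minimal model program, because Zhang \cite{Zha06} and Hacon--McKernan \cite{HM07} proved that a resolution of a variety of Fano type is rationally connected. Results of this kind underlie the computation of $\h$-differential forms on klt spaces by Huber and J\"order \cite[Sec.~5]{HJ14}.

In characteristic $p>0$ the principle fails for K\"ahler differentials \cite{Kol95}. Ertl and Miller \cite{EM17} proposed to carry out the programme of Huber and J\"order with the rational Witt differentials $W\Omega^n_{\QQ}$ instead. They described the $\h$-sheafification $W\Omega^n_{\QQ,\h}$ and treated normal crossings and quotient singularities, but not klt spaces. For Witt coefficients the principle has arithmetic content. It is the mechanism behind Esnault's theorem that a smooth Fano variety over a finite field has a rational point \cite{Esn03}.

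For singular varieties much less was known. Gongyo, Nakamura and Tanaka extended Esnault's theorem to threefolds of Fano type for $p>5$ by means of the minimal model program \cite{GNT19}. Rational chain connectedness has been studied for globally $+$-regular varieties in \cite{OPTWX26}, and was recently proved for globally $F$-regular varieties by Jovinelly, Lehmann and Riedl \cite{JLR26}. We obtain the following result in every dimension and characteristic.

\begin{theorem*}[Thm.~\ref{thm:Witt}, Cor.~\ref{cor:points}]
Let $X$ be a variety of Fano type over a perfect field $k$ of characteristic $p>0$, and let $\widetilde X\to X$ be a quasi-resolution, for instance a projective resolution. Then for all $i>0$
$$
H^i(\widetilde X,W\OO_{\QQ})=0\qquad\text{and}\qquad W\Omega^i_{\QQ,\h}(\widetilde X)=W\Omega^i_{\QQ,\h}(X)=0 .
$$
If $k$ is finite, then $|\widetilde X(k)|\equiv1 \bmod |k|$. In particular $X$ has a rational point.
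\end{theorem*}

Quasi-resolutions always exist. Since resolutions may not, one has to say what is meant by klt. We ask that the pair remain log canonical under small perturbations of the boundary (Definition~\ref{def:klt}). For a pair which has a log resolution this is the usual condition.

The geometric statement behind the theorem is a characteristic $p$ form of the result of Zhang and Hacon--McKernan.

\begin{theorem*}[Thm.~\ref{thm:uniruled}]
Let $X$ be of Fano type over an algebraically closed field of characteristic $p>0$. If $X\dashrightarrow Y$ is a dominant rational map and $\dim Y>0$, then $Y$ is uniruled.
\end{theorem*}

It is essential here that all rational maps are allowed. Rational chain connectedness of $X$ itself would not suffice. The cone over a plane cubic is a log canonical Fano surface and is rationally chain connected, but it dominates an elliptic curve, and its resolution has $H^1(W\OO_{\QQ})\neq0$.

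As in \cite{Zha06}, we assume that $Y$ is not uniruled and construct subsheaves of a direct image on $Y$ which are too positive. They are obtained by iterating the Cartier operator, an idea taken from the semipositivity theorems of Patakfalvi \cite{Pat14} and Ejiri \cite{Eji17} and from Siu's induction \cite{Siu98}. Three obstacles have to be overcome.

The first is that klt singularities need not be $F$-pure, so that the Cartier operator is not surjective on $X$. As in \cite{HKK17,EM17}, we replace resolutions by valuation rings. In Section~\ref{sec:val} we show that a pole bound which holds on all divisorial valuations holds on every valuation up to an arbitrarily small error. This makes the Cartier operator surjective on some birational model.

The second obstacle is the indeterminacy of $X\dashrightarrow Y$. It is removed by the following result, which needs no assumption on the singularities.

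\begin{theorem*}[Thm.~\ref{thm:divisor}]
A divisor of positive discrepancy over a pair $(X,\Delta)$ is covered by rational curves which are contracted in $X$.
\end{theorem*}

The third obstacle is that the geometric generic fibre may be non-normal or non-reduced, in which case semipositivity relative to $Y$ fails. We therefore use the absolute Frobenius $F$. In Section~\ref{sec:slopes} we show that on a non-uniruled variety the sheaves $F^e_*\omega_Y$ and their Frobenius pull-backs have no quotients of negative slope. The pieces are assembled in the last section.

\section{Preliminaries and notation}

The ground field $k$ is perfect of characteristic $p>0$, and $q=p^e$ always denotes a power of $p$. In Sections~\ref{sec:val}--\ref{sec:slopes} we take $k$ algebraically closed and uncountable. Varieties are integral, $F$ is the absolute Frobenius, and uniruled varieties are allowed to be inseparably uniruled.

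\subsection{Forms of top degree}\label{sec:forms}

Let $K/k$ be a function field of transcendence degree $n\geqslant1$ and put $\omega_K=\Omega^n_{K/k}$. For $x\in K^n$ we write $dx=dx_1\wedge\dots\wedge dx_n$. The tuple $x$ is a $p$-basis if and only if $dx\neq0$, and then we put $\dlog x=dx/(x_1\cdots x_n)$. In this case every $f\in K$ has a unique expansion $f=\sum f_a^qx^a$ with $a\in\{0,\dots,q-1\}^n$, and the iterated Cartier operator is
\begin{equation}\label{eq:cartier}
C^e(f\,dx)=f_{(q-1,\dots,q-1)}\,dx .
\end{equation}
It does not depend on $x$ and fixes $\dlog x$. For $j\in\ZZ$ we extend it to
$$
C^e\colon\omega_K^{1+qj}\to\omega_K^{1+j},\qquad C^e(\xi^q\eta)=\xi\,C^e(\eta)\quad\text{for }\xi\in\omega_K^j,\ \eta\in\omega_K .
$$

Let $w$ be a divisorial valuation of $K$ with residue field $\ell$. A $p$-basis $y$ is {\bf adapted} to $w$ if $y_1$ is a uniformiser and $y_2,\dots,y_n$ are units whose residues form a $p$-basis of $\ell$. For $\theta\in\omega_K^r$ we put
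$$
\ord_w\theta=w\big(\theta/(dy)^r\big),\qquad a_w(\theta)=w\big(\theta/(\dlog y)^r\big)=\ord_w\theta+r .
$$
Every form $\dlog x$ has at most a simple pole along $w$. Hence for $r\geqslant0$
\begin{equation}\label{eq:max}
a_w(\theta)=\max\nolimits_x\, w\big(\theta/(\dlog x)^r\big),
\end{equation}
where $x$ runs over all $p$-bases. The residue maps the forms with $a_w\geqslant0$ onto $\omega_\ell^r$ and is multiplicative. From \eqref{eq:cartier} for an adapted basis one reads off that $C^e$ preserves the condition $\ord_w\geqslant0$, commutes with the residue, and satisfies $a_w(C^e\theta)\geqslant a_w(\theta)/q$.

We use two standard facts on valuations. The restriction of a divisorial valuation to a subfield is trivial or a multiple of a divisorial valuation. The space of all valuation rings of $K/k$ is quasi-compact for the topology generated by the sets $\{V: f\in V\}$.

A product of subspaces or subsheaves of the spaces $\omega_K^j$ means the span of all products, and $U^{\cdot q}$ is the $q$-fold product of $U$ with itself.

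\begin{lemma}\label{lem:serre}
Let $k\subset\kappa\subset K$ be a subfield, $T$ a projective model of $K/\kappa$, and $H$ an ample Cartier divisor on $T$. Let $\N\subset\omega_K^j$ and $\N'\subset\omega_K^{j'}$ be invertible subsheaves, and let $\Phi\subset\omega_K^{1+q(j'-j-1)}$ be a finite-dimensional $\kappa$-subspace with $\N'\subset C^e(\Phi\,\N^q)$. Then for $b\gg0$
$$
H^0(T,\N'(bH))\subset C^e\big(\Phi\cdot H^0(T,\N(bH))^{\cdot q}\big).
$$
\end{lemma}

\begin{proof}
The map $F^e_*(\Phi\otimes_\kappa\N^q)\to C^e(\Phi\,\N^q)$ is a surjection of coherent sheaves. By Serre vanishing its twist by $bH$ is surjective on global sections for $b\gg0$. By Serre vanishing for the ideal of the diagonal in the $q$-fold product of $T$, we also have $H^0(\N^q(qbH))=H^0(\N(bH))^{\cdot q}$ for $b\gg0$.
\end{proof}

\subsection{Varieties of Fano type}

A {\bf pair} $(X,\Delta)$ consists of a normal projective variety and an effective $\QQ$-divisor such that $r(K_X+\Delta)$ is Cartier for some $r>0$. We regard $\OO(r(K_X+\Delta))$ as a subsheaf of $\omega^r_{k(X)}$. If $\theta$ generates it at the centre of a divisorial valuation $w$, the {\bf log discrepancy} of $w$ is $A(w)=a_w(\theta)/r$. The discrepancy is $A(w)-1$.

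\begin{definition}\label{def:klt}
Let $k$ be algebraically closed. A pair $(X,\Delta)$ is {\bf klt} if for every effective Cartier divisor $G$ there is $\delta>0$ such that $A(w)\geqslant\delta\,w(G)$ for all divisorial valuations $w$. We call $X$ of {\bf Fano type} if there is a klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample. A variety over a perfect field is of Fano type if its base change to the algebraic closure is a variety of Fano type.
\end{definition}

If $(X,\Delta)$ has a log resolution, the first condition is equivalent to $A(w)>0$ for all $w$. By Kodaira's lemma one may replace ample by nef and big in the definition of Fano type.

\begin{lemma}\label{lem:basechange}
Klt pairs remain klt under an extension $k\subset k'$ of algebraically closed fields.
\end{lemma}

\begin{proof}
Let $\Spec R\subset X$ be an open set on which we have a generator $\theta$ as above. Let $w$ run over the divisorial valuations of $k'(X)$ with centre in $\Spec R_{k'}$. Each $w$ is defined over a finitely generated extension of $k$, so its restriction to $k(X)$ is trivial or a multiple of a divisorial valuation. By \eqref{eq:max}, for $0\neq c\in R$ the value $w(c)$ is therefore bounded by a constant times $A(w)$. We need the same for $0\neq c\in R_{k'}$.

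Choose a separable Noether normalisation $k[x]\subset R$. Then $c$ divides a non-zero $P\in k'[x]$. For $q>\deg P$ there is a monomial $x^a$ such that $C^e(Px^adx)$ is a non-zero constant times $dx$. Hence
$$
w(c)\leqslant w(P)\leqslant(q-1)\,a_w(dx)=(q-1)\Big(A(w)+\tfrac1r\,w\big((dx)^r/\theta\big)\Big).
$$
Since $(dx)^r/\theta\in R$, the claim follows.
\end{proof}

\subsection{Witt differentials and quasi-resolutions}

We write $W\Omega^\bullet$ for the de~Rham--Witt complex \cite{Ill79} and $W\Omega^n_{\QQ}=W\Omega^n\otimes\QQ$. By \cite[Cor.~5.6]{EM17} the $\h$-Witt differentials of a variety $X$ are
\begin{equation}\label{eq:h}
W\Omega^n_{\QQ,\h}(X)=\varprojlim_{T\to X}W\Omega^n_{\QQ}(T),
\end{equation}
where $T$ runs over the smooth $k$-schemes of finite type over $X$. We use only this formula, and the reader may take it as a definition.

By a {\bf quasi-resolution} of a normal projective variety $X$ we mean a surjective, generically finite and generically purely inseparable morphism $\widetilde X\to X$, where $\widetilde X=X_1/G$ is the quotient of a smooth projective variety by a finite group. These exist by \cite[Cor.~5.15]{dJ97}, and they are quasi-resolutions in the sense of \cite[Def.~4.3.1]{CR12}.

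\section{Differential forms on valuation rings}\label{sec:val}

The right hand side of \eqref{eq:max} makes sense as a supremum for any real valuation. It is closely related to Temkin's K\"ahler seminorm \cite{Tem16} and to Canton's log discrepancy \cite{Can17}, which Canton compares with the classical one under the assumption of log resolutions. We need the following unconditional statement.

\begin{proposition}\label{prop:val}
Let $R$ be a finitely generated $k$-algebra with fraction field $K$, and let $0\neq g\in R$ be such that $R_g$ is smooth. Let $0\neq\theta\in\omega_K^r$, $r\geqslant1$, be regular on $\Spec R_g$. Let $v$ be a valuation of $K$ of any rank whose ring $V$ contains $R$, and let $\eps\in\QQ_{>0}$.
\begin{enumerate}
\item If $a_w(\theta)\geqslant0$ for all divisorial $w$ with centre in $\Spec R$, then there is a $p$-basis $y$ with $v(\theta/(\dlog y)^r)\geqslant-\eps\,v(g)$.
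\item If $\ord_w\theta\geqslant0$ for all such $w$, then there is a $p$-basis $x\in V^n$ with $v(\theta/(dx)^r)\geqslant-\eps\,v(g)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The conclusion of (ii) implies that of (i), with $y=x$. The valuation ring $V_0=V[1/g]$ has a centre on the smooth scheme $\Spec R_g$, so there is a $p$-basis $x\in R^n$ with $\theta/(dx)^r\in V_0$. This settles the case $v(g)=0$. Assume $v(g)>0$ and put
$$
\nu(f)=\sup\{s\in\QQ: v(f)\geqslant s\,v(g)\}\in[-\infty,\infty].
$$
Then $V_0=\{\nu>-\infty\}$, its maximal ideal is $\{\nu=\infty\}$, and $\nu$ induces a real valuation on its residue field. The ring $V_1=\{\nu\geqslant0\}$ is a localisation of $V$, and $\nu(f)>0$ implies $f\in V$.

Let $\alpha>-\infty$ be the supremum of $\nu(\theta/(dx)^r)$ over all $p$-bases $x\in V^n$. If $\alpha\geqslant0$ we are done, so assume $\alpha<0$. Choose a rational $\eta>0$ with $\alpha+rn\eta<0$, and $\delta>0$ with $np\delta<\eta$. Choose $x\in V^n$ such that $h=\theta/(dx)^r$ satisfies $\nu(h)\geqslant\alpha-\delta$. If $\nu(V_0^\times)$ is discrete, the supremum is attained and we take $\delta=0$ instead. Write $\partial_i=\partial/\partial x_i$. Replacing $x_i$ by $f\in V$ multiplies $dx$ by $\partial_if$, so the definition of $\alpha$ gives
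\begin{equation}\label{eq:der}
\nu(\partial_if)\geqslant-\delta\qquad\text{for all }f\in V .
\end{equation}
We also recall Taylor's formula: in the expansion $f=\sum f_a^px^a$, each $f_a^p$ is a $k[x]$-linear combination of the derivatives $\partial^bf$ with $b\in\{0,\dots,p-1\}^n$.

\smallskip
\emph{The discrete case.} An element of $V_1$ has the form $f/z^p$ with $f\in V$ and $\nu(z)=0$. Hence the $\partial_i$ preserve $V_1$. By Taylor's formula and induction, $V_1$ is free over $V_1^q$ on the monomials $x^a$. If $0\neq P\in k[x]$ and $q>\deg P$, it follows that $P/g^q\notin V_1$, so $\nu(P)<\infty$. Thus $V_0$ contains $k(x)$ and equals $K$, and $V_1$ is a discrete valuation ring.

Since $V_1$ is free of rank $p^n$ over $V_1^p$, its residue field $\ell$ satisfies $[\ell:\ell^p]=p^{n-1}$. Therefore $\ell$ has transcendence degree at least $n-1$ and $V_1$ is divisorial (compare \cite{DS16}). Take an adapted $p$-basis $y$. We have $y_1\in V$, and after inverting some of the other $y_i$ we have $y\in V^n$. In case (i) the hypothesis gives $\nu(\theta/(\dlog y)^r)\geqslant0$, and in case (ii) it gives $\nu(\theta/(dy)^r)\geqslant0$. This proves the proposition in the discrete case.

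\smallskip
\emph{The dense case.} Suppose that $\nu(V_0^\times)$ is dense in $\RR$. We construct a divisorial valuation with centre in $\Spec R$ and $a_w(\theta)<0$, which contradicts either hypothesis.

Apply \eqref{eq:der} to $f/z^p$ with $p\,\nu(z)$ approaching $\nu(f)$ from below. This gives $\nu(\partial_if)\geqslant\nu(f)-\delta$ for all $f\in V_0$. By Taylor's formula and induction on $e$, the expansion $f=\sum f_a^qx^a$ satisfies
\begin{equation}\label{eq:coeff}
q\,\nu(f_a)\geqslant\nu(f)-n(q-1)\delta .
\end{equation}
In particular $\nu$ is finite on non-zero polynomials in $x$. So again $V_0=K$, and $\nu$ is a real valuation of $K$.

Let $\tau\colon K\to K[[t_1,\dots,t_n]]$ be the homomorphism of $k$-algebras with $\tau(x)=x+t$ which is the identity modulo $t$. Modulo $(t_1^q,\dots,t_n^q)$ it sends $f$ to $\sum f_a^q(x+t)^a$. For $b\neq0$ apply \eqref{eq:coeff} with the least $q>\max b_i$. We find that the coefficient of $t^b$ in $\tau(f)$ has value at least $\nu(f)-np\delta|b|$.

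For a real valuation $w$ of $K$, let $w_\eta$ be the Gauss valuation of $K(t)$ with $w_\eta(t_i)=\eta$. As $np\delta<\eta$, the series $\tau(f)$ converges for $\nu_\eta$, and $\nu_\eta(\tau(f)-f)>\nu(f)$ for $f\neq0$.

Write $K=k(x,z)$, and let $P\in k[x,Z]$ be an irreducible equation of $z$. Choose a finite set $\Sigma\subset k[x,Z]$ of polynomials not vanishing at $(x,z)$, with $\partial P/\partial Z\in\Sigma$. We arrange that $g$, $h$ and a set of generators of $R$ are quotients of values $Q(x,z)$ with $Q\in\Sigma$. Let $z_N\in K[t]$ be the truncations of $\tau(z)$. As $N\to\infty$, the values $\nu_\eta(z_N)$ are bounded below, $\nu_\eta(P(x+t,z_N))$ tends to $\infty$, and eventually
\begin{equation}\label{eq:Q}
\nu_\eta\big(Q(x+t,z_N)-Q(x,z)\big)>\nu\big(Q(x,z)\big)\qquad\text{for all }Q\in\Sigma .
\end{equation}

For fixed $N$ these quantities involve only finitely many elements $c\in K^\times$. On these elements, on $x$ and on $h$, we approximate $\nu$ by a multiple $w$ of a divisorial valuation with $w(g)=1$ and $w\geqslant0$ on $R$. To find $w$, adjoin to $R$ elements $c^m/g^i$ and $g^j/c^m$ with $i/m<\nu(c)<j/m$. The element $g$ is not a unit of the resulting ring, and we take a component of $\{g=0\}$ in its normalisation.

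Take $N$ large and then the approximation close. Then \eqref{eq:Q} holds for $w$, and $w(h)+rn\eta<0$. Newton's method gives a root $z'$ of $P(x+t,Z)$ in the completion $\widehat E$ of $(K(t),w_\eta)$. It is so close to $z_N$ that $w_\eta(Q(x+t,z'))=w(Q(x,z))$ for all $Q\in\Sigma$. Define
$$
\iota\colon K\to\widehat E,\qquad (x,z)\mapsto(x+t,z'),\qquad\text{and}\qquad u=w_\eta\circ\iota .
$$
The valuation $u$ agrees with $w$ on $g$, on $h$ and on the generators of $R$. Since $\eta$ is rational, $w_\eta$ is a multiple of a divisorial valuation on $K(t)$ and on its finite extension $K(t,z')$. Hence so is $u$.

The derivations $t_i\,\partial/\partial t_i$ do not decrease $w_\eta$, so they extend to $\widehat E$. Moreover $\partial/\partial t_i\circ\iota=\iota\circ\partial_i$, as both sides agree on $k(x)$. For every $p$-basis $y$ it follows that
$$
u(\dlog y/dx)=w_\eta\Big(\det\Big(\frac{1}{\iota(y_j)}\frac{\partial\,\iota(y_j)}{\partial t_i}\Big)\Big)\geqslant-n\eta .
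$$
Therefore $u(\theta/(\dlog y)^r)\leqslant w(h)+rn\eta<0$. For $y$ adapted to $u$ this is the desired contradiction.
\end{proof}

\section{Rational curves on exceptional divisors}\label{sec:div}

\subsection{Pluricanonical forms without resolution}

Let $S$ be a normal projective variety of dimension $n\geqslant1$ with function field $K$, and let $\rho\colon S\to\PP^N$ be a morphism, possibly constant. We call $S$ {\bf $\rho$-uniruled} if a general point lies on a rational curve contracted by $\rho$. Otherwise no such curve passes through a very general point, because these curves form countably many families. Fix an effective Cartier divisor $M$ with $\OO(M)\cong\rho^*\OO(2n)$.

\begin{lemma}\label{lem:psef}
If $S$ is not $\rho$-uniruled, then the Weil $\QQ$-divisor $K_S+M+\eps H$ is big for every ample $H$ and every rational $\eps>0$.
\end{lemma}

\begin{proof}
Let $S'\to S$ be a normalised blow-up, centred in the singular locus, with two properties. The pull-back of $\Omega^n_S$ generates an invertible subsheaf $\OO(\widehat K)\subset\omega_K$, and the $n$-th Fitting ideal of $\Omega_S^1$ generates an invertible ideal $\OO(-J)$. The Cartier divisor $D=\widehat K+nJ$ pushes forward to $K_S$. So it suffices to show that $D+M$ is pseudo-effective.

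Suppose it is not. By the duality of \cite{BDPP13}, which holds in any characteristic \cite[Thm.~2.22]{FL17}, there is a smooth projective curve $B\to S'$ through a very general point with $(D+M)\cdot B<0$. Composing with Frobenius, we make $-D\cdot B$ as large as we like while the genus $g$ stays fixed. Let $\sigma\colon B\to S$ be the induced map. We view it as a section of $S\times B\to B$ and apply N\'eron smoothening \cite[Ch.~3]{BLR90}, in the following explicit form.

Let $b\in B$ have uniformiser $\varpi$, and let $\delta$ be the multiplicity of $J|_B$ at $b$. This is the length of the torsion of $\sigma^*\Omega_S^1$ at $b$. Embed $S\times B$ locally in an affine space over $B$ with coordinates $z_1,\dots,z_{n+c}$, so that the section is the origin. After a linear change of coordinates there are $c$ equations of the form
$$
\varpi^{\delta_i}z_i+(\text{terms of degree}\geqslant2),\qquad \delta_1+\dots+\delta_c=\delta .
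$$
Substitute $z=\varpi^\delta z'$ and divide by $\varpi^{\delta+\delta_i}$. The equations remain integral and have linear parts $z'_i$. Hence the closure of the generic fibre in the new coordinates is smooth over $B$ along the section.

Doing this at all $b$ with $\delta>0$, we obtain $\mathcal S\to S\times B$, an isomorphism over a dense open subset of $B$. The section lifts to $\mathcal S$, and its normal bundle has degree $-D\cdot B$. The sections which agree with it at $m$ given points therefore form a family of dimension at least $-D\cdot B+n(1-g-m)$ \cite[II.1.7]{Kol96}. This is positive for $m=\lfloor-D\cdot B/n\rfloor-g$.

Choose the $m$ points with very general images in $S$. For an ample $\QQ$-divisor $H'$, bend and break \cite[Prop.~3.5]{Deb01} gives a rational curve $\Lambda\subset S$ through one of these images with $H'\cdot\Lambda\leqslant2H'\cdot B/m$. Take $H'=M/2n+\eps'H$ with $\eps'$ small. Since $M\cdot B<-D\cdot B$, the bound is less than $1$ for a high power of Frobenius. Then $\rho$ contracts $\Lambda$, a contradiction.
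\end{proof}

The next statement replaces the Weil divisor $K_S$ by a line bundle on which the Cartier operator behaves as it does on a smooth variety.

\begin{proposition}\label{prop:mather}
Assume that $S$ is not $\rho$-uniruled. Let $H$ be ample and $\eps\in\QQ_{>0}$. Then there are a normal projective birational model $S'\to S$ and an invertible subsheaf $\K\subset\omega_K$ on $S'$ such that
\begin{enumerate}
\item $\K$ is locally generated by a form $dx$ with $x_1,\dots,x_n$ regular functions,
\item $\K+M+\eps H$ is big.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $H$ is the pull-back of the hyperplane at infinity under a finite separable map $S\to\PP^n$ with affine coordinates $z$. Fix $r\geqslant2$ with $(n+3)/r\leqslant\eps$, and put $D=rM+(n+2)H$.

Let $S'\to S$ be any normal projective birational model. By Lemma~\ref{lem:psef}, $(r-1)(K_{S'}+M)+H$ is big, so its $q$-th multiple has a non-zero section $s\in\omega_K^{(r-1)q}$ for large $q$. By \eqref{eq:cartier} there is $a\in\{0,\dots,q-1\}^n$ with $C^e(s\,z^adz)\neq0$. The poles of $z^adz$ are bounded by $q(n+1)H$. Hence $H^0(S',rK_{S'}+D)\neq0$.

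These finite-dimensional subspaces of $\omega_K^r$ decrease as $S'$ increases, so they have a common element $\theta\neq0$. It satisfies $\ord_w\theta+w(D)\geqslant0$ for all divisorial $w$.

Let $G$ be an effective Cartier divisor containing the singular locus of $S$, and choose a rational $\eps'>0$ with $H-\eps'G$ ample. Apply Proposition~\ref{prop:val}(ii) on affine open sets to the product of $\theta$ and a local equation of $D$. It shows that every valuation ring $V$ of $K/k$ contains a $p$-basis $x$ with
\begin{equation}\label{eq:open}
v\big(\theta/(dx)^r\big)+v(D+\eps'G)\geqslant0 .
\end{equation}
For fixed $x$ these are open conditions on $V$, so finitely many tuples $x$ suffice.

Let $S_1\to S$ be a projective birational model on which all entries of these tuples define morphisms to $\PP^1$. If such a tuple lies in $V^n$, it is regular at the centre of $V$ on $S_1$. Let $S'\to S_1$ be a normalised blow-up on which $\Omega^n_{S_1}$ generates an invertible sheaf $\K\subset\omega_K$. Then (i) holds. By \eqref{eq:open}, the divisor of $\theta$ as a rational section of $\K^r$ is at least $-D-\eps'G$. Hence $r(\K+M)+(n+3)H$ is big, which gives (ii).
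\end{proof}

\subsection{Divisors of positive discrepancy}

In characteristic $0$ the following theorem is a consequence of the minimal model program. Here we let the Cartier operator act on the graded ring of the valuation.

\begin{theorem}\label{thm:divisor}
Let $(X,\Delta)$ be a pair and $\pi\colon\Gamma\to X$ a birational morphism from a normal projective variety. If $S\subset\Gamma$ is a prime divisor with $A(S)>1$, then a general point of $S$ lies on a rational curve in $S$ which is contracted by $\pi$.
\end{theorem}

\begin{proof}
Since $\Delta\geqslant0$, the divisor $S$ is exceptional, so $\dim S\geqslant1$. Let $w=\ord_S$, with uniformiser $t$ and residue field $\ell$. Put $Z=\pi(S)$ and $\kappa=k(Z)$, and let $R$ be the local ring of $X$ at the generic point of $Z$. For $j\geqslant0$ let $R_j\subset\omega_{k(X)}^j$ be the stalk of $\OO(jK_X)$ at this point. For $m\in\ZZ$ we define finite-dimensional $\kappa$-subspaces
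$$
\gr_{j,m}=\big\{\res(t^{-m}\psi):\ \psi\in R_j,\ a_w(\psi)\geqslant m\big\}\subset\omega_\ell^j .
$$
They have the following properties.
\begin{itemize}
\item[(a)] $\gr_{j,m}\cdot\gr_{j',m'}\subset\gr_{j+j',m+m'}$ and $C^e(\gr_{1+qj,qm})\subset\gr_{1+j,m}$.
\item[(b)] $\gr_{j,m}=0$ for $m<jA(w)$.
\item[(c)] For a finite subset $U\subset\omega_\ell^j$ and every sufficiently large $m$, there is $h\in\ell^\times$ with $hU\subset\gr_{j,m}$.
\end{itemize}
Property (a) follows from Section~\ref{sec:forms}. For (b), let $\theta$ be a local generator of $\OO(r(K_X+\Delta))$. Every $\psi\in R_j$ satisfies $\psi^r\in\theta^jR$, so $a_w(\psi)\geqslant jA(w)$. For (c), lift $U$ to forms with $a_w\geqslant0$ and multiply by a common denominator in $R$. Its value can be any large integer, since the semigroup $w(R\smallsetminus0)$ generates $\ZZ$.

Assume that the theorem fails, and replace $S$ by its normalisation. Let $H$ be a very ample effective divisor on $S$ and $\Sigma\subset\ell$ a basis of $H^0(S,H)$. By (c), a non-zero multiple of $\Sigma$ lies in $\gr_{0,m_0}$ for some $m_0\geqslant1$. Apply Proposition~\ref{prop:mather} with $\rho=\pi$ and $\eps=1/2m_0$. Let $T$ be the generic fibre of $S'\to Z$. As $M$ is trivial on $T$, a positive multiple of $\K+\eps H$ is effective on $T$.

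Let $\Omega$ be a finite set of forms $dx$ as in Proposition~\ref{prop:mather}(i), one for each member of an open cover of $T$. Fix a large $q$ and put $i=\lceil\eps q\rceil$. Then $q-im_0$ is large, so by (a) and (c) there is $h\in\ell^\times$ with
$$
h\,\Sigma^{\cdot i}\,\Omega\subset\Phi:=\gr_{1,q}.
$$
Near a given point of $T$, let $dx\in\Omega$ be the chosen generator of $\K$, and let $c\in\Sigma^{\cdot i}$ generate $\OO(iH)$. Write $hc=\sum h_a^qx^a$. Then
$$
h_a\,dx=C^e\big(x^{(q-1,\dots,q-1)-a}\,hc\,dx\big)\in C^e(\Phi\,\OO_T),\qquad hc\,(dx)^q=\sum x^a(h_a\,dx)^q .
$$
Let $T'\to T$ be a blow-up on which the coherent sheaf $C^e(\Phi\,\OO_T)$ generates an invertible sheaf $\N\subset\omega_\ell$. The two formulas show that $h\,\K^q(iH)\subset\N^q$. Hence some power $\N^s$ with $s>0$ has a non-zero section $\psi$.

By construction $\N\subset C^e(\Phi\,\OO_{T'})$, and so $\N^{j+1}\subset C^e(\Phi\,\N^{jq})$ for all $j$. Put $U_j=H^0(T',\N^j(H'))$ for a sufficiently ample divisor $H'$. Then $U_0\neq0$, and Lemma~\ref{lem:serre} gives
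$$
U_{j+1}\subset C^e(\Phi\cdot U_j^{\cdot q})\quad\text{for }0\leqslant j<s,\qquad\text{while}\qquad\psi\,U_0\subset U_s .
$$
If $\xi U_j\subset\gr_{j',m}$ for some form $\xi$ and some $j<s$, then (a) yields
$$
\xi U_{j+1}\subset C^e\big(\Phi\cdot(\xi U_j)^{\cdot q}\big)\subset C^e(\gr_{1+qj',\,q+qm})\subset\gr_{j'+1,m+1}.
$$
By (c) we may start from $h'U_0\subset\gr_{0,m}$ with $h'\neq0$. Repeating the last step, we obtain
$$
0\neq h'\psi^NU_0\subset\gr_{Ns,\,m+Ns}\qquad\text{for all }N\geqslant0.
$$
Since $A(w)>1$, this contradicts (b) for large $N$.
\end{proof}

\section{Slopes on non-uniruled varieties}\label{sec:slopes}

In this section $Y$ is a smooth quasi-projective variety of positive dimension with function field $\kappa$. We fix a homomorphism $\deg\colon\Pic(Y)\to\ZZ$ which is non-negative on effective divisors. Sheaves are coherent and torsion free. Removing closed subsets of codimension two changes nothing, so we treat them as locally free.

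\subsection{Frobenius pull-backs and tensor products}

The slope $\mu(E)=\deg(\det E)/\rk E$ has the usual Harder--Narasimhan theory, with extremal slopes $\mu_{\min}$ and $\mu_{\max}$. We put
$$
\lambda(E)=\inf\nolimits_e\ \mu_{\min}(F^{e*}E)/p^e .
$$
If $E\to E'$ is generically surjective, then $\lambda(E')\geqslant\lambda(E)$. For an extension $E$ of $E''$ by $E'$ we have $\lambda(E)\geqslant\min(\lambda(E'),\lambda(E''))$. The same holds for $\mu_{\min}$.

Let $g\colon Y'\to Y$ be finite and surjective of degree $s$ with $Y'$ normal, and let $D$ be a divisor on $Y'$. We have $c_1(g_*\OO(D))=c_1(g_*\OO)+g_*D$ and $g_*\omega_{Y'}=(g_*\OO)^\vee\otimes\omega_Y$. Therefore
\begin{equation}\label{eq:RR}
\mu(g_*\OO(D))=\frac{\deg g_*D}{s}+\frac{\deg K_Y}2-\frac{\deg g_*K_{Y'}}{2s}.
\end{equation}
Filtering a sheaf $Q$ by line bundles, we deduce $\mu(F^e_*Q)=\mu(Q)/q+\frac{q-1}{2q}\deg K_Y$.

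For the usual polarisations, the next two lemmas are due to Langer \cite[Sec.~2]{Lan04} and to Ramanan--Ramanathan \cite{RR84}. We include proofs because our degree is more general.

\begin{lemma}\label{lem:langer}
The infimum defining $\lambda(E)$ is attained.
\end{lemma}

\begin{proof}
Let $x$ be a $p$-basis of $\kappa$ and $D$ the sum of the polar divisors of the $x_i$. For every $e$, the monomials $x^a$ are sections of $(F^e_*\OO)(D)$ which generate it generically. If $Q$ is a quotient of $F^{e*}E$, then $F^e_*Q$ is a quotient of $E\otimes F^e_*\OO$. Hence $\mu(F_*^eQ)\geqslant\mu_{\min}(E)-\deg D$. So there is a constant $c$ with $\lambda(E)\geqslant\mu_{\min}(E)-c$ for all $E$.

Let $N_e\subset F^{e*}E$ be the sum of all subsheaves with $\lambda>p^e\lambda(E)$. It is saturated, and $Q_e=F^{e*}E/N_e$ is non-zero. As $F^*N_e\subset N_{e+1}$, we have $Q_{e+1}=F^*Q_e$ for large $e$. The maximal destabilising subsheaf $Q'$ of $Q_e$ has $\lambda(Q')\leqslant p^e\lambda(E)$, for otherwise its preimage would lie in $N_e$. Thus $\mu(Q_e)\leqslant\mu(Q')\leqslant p^e\lambda(E)+c$. Since $\mu(Q_e)/p^e$ is eventually constant, it is eventually equal to $\lambda(E)$.
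\end{proof}

\begin{lemma}\label{lem:RR}
If a line bundle $N$ admits a non-zero map to $\Sym^m(E^\vee)$ with $m\geqslant1$, then $\deg N\leqslant-m\lambda(E)$.
\end{lemma}

\begin{proof}
Put $G=E^\vee$. It suffices to prove $\deg N\leqslant m\,\mu_{\max}(G)$ after a Frobenius pull-back. A generator $s\in\Sym^mG_\kappa$ of $N_\kappa$ is unstable for $\mathrm{GL}(G_\kappa)$. It has an optimal one-parameter subgroup over the perfect closure of $\kappa$ \cite[Thm.~4.2]{Kem78}, hence over $\kappa$ after a Frobenius pull-back. This gives a saturated filtration $0=G_0\subset\dots\subset G_l=G$ with graded pieces $\bar G_i$ of weights $a_1>\dots>a_l$.

Let $\bar s\in\Sym^m(\bigoplus\bar G_{i,\kappa})$ be the component of $s$ of lowest weight. By \cite[Prop.~1.12]{RR84} there is a homogeneous polynomial $P$ of degree $d>0$ on this weight space with $P(\bar s)\neq0$, which transforms under $\prod\mathrm{GL}(\bar G_i)$ by the character $\prod\det_i^{ca_i}$ for some $c>0$. The representation is polynomial, so $a_i\geqslant0$. The action of scalars gives $dm=c\sum a_i\rk\bar G_i$.

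Semi-invariants commute with field extension, so we may take $P$ with constant coefficients. It then defines a non-zero map $N^d\to\bigotimes(\det\bar G_i)^{ca_i}$. With $a_{l+1}=0$ we get
$$
d\deg N\leqslant c\sum(a_i-a_{i+1})\deg G_i\leqslant dm\,\mu_{\max}(G).\qedhere
$$
\end{proof}

We need a tensor product inequality in which only one of the factors is measured by $\lambda$.

\begin{lemma}\label{lem:tensor}
For all sheaves $E$ and $G$ one has $\mu_{\min}(E\otimes G)\geqslant\mu_{\min}(E)+\lambda(G)$.
\end{lemma}

\begin{proof}
Let $Q$ be a quotient of $E\otimes G$. Regard $E_\kappa\otimes G_\kappa\to Q_\kappa$ as a representation $(E_\kappa,Q_\kappa)$ of the Kronecker quiver with $\rk G$ arrows. Its Harder--Narasimhan filtration defines saturated filtrations $(E_i,Q_i)$ of $(E,Q)$. The graded pieces $(\bar E_i,\bar Q_i)$ are generically semistable representations, and the ratios $t_i=\rk\bar Q_i/\rk\bar E_i$ increase with $i$. They are finite because $E\otimes G\to Q$ is surjective.

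Let $t_i>0$. Semistability persists over $\bar\kappa$, since a finite scalar extension of a representation is, over $\kappa$, a direct sum of copies of it. By \cite{Kin94} some semi-invariant of positive degree does not vanish on the $i$-th piece, and by \cite{DW00} semi-invariants are spanned by determinants (see also \cite[Sec.~6]{AK07}). This means that there are $a,b>0$ and a $b\times a$ matrix with entries in $G_{\bar\kappa}$ which induces an isomorphism $\bar E_{i,\bar\kappa}^{\oplus a}\to\bar Q_{i,\bar\kappa}^{\oplus b}$. As a function of the matrix, the determinant is a non-zero map
$$
(\det\bar E_i)^a\otimes(\det\bar Q_i)^{-b}\to\Sym^{b\rk\bar Q_i}\big((G^{\oplus ab})^\vee\big).
$$
Since $a/b=t_i$, Lemma~\ref{lem:RR} gives $\deg\bar Q_i\geqslant t_i\deg\bar E_i+\lambda(G)\rk\bar Q_i$. This also holds if $t_i=0$. Put $t_0=0$ and sum over $i$ to obtain
$$
\deg Q-\lambda(G)\rk Q\ \geqslant\ \sum(t_i-t_{i-1})\deg(E/E_{i-1})\ \geqslant\ \mu_{\min}(E)\rk Q .\qedhere
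$$
\end{proof}

\subsection{Frobenius direct images}

The idea of the next proof is that a sheaf which is strongly destabilised by Frobenius generates a purely inseparable extension of $\kappa$ whose canonical class has negative degree.

\begin{proposition}\label{prop:positive}
If $Y$ is not uniruled, then for every sheaf $E$ and every $q=p^e$
\begin{enumerate}
\item $\lambda(E)\geqslant\mu_{\min}(E)-\frac12\deg K_Y$,
\item $\lambda\big(F^e_*(E\otimes\omega_Y)\big)\geqslant\mu_{\min}(E)/q$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), Lemma~\ref{lem:langer} gives some $q$ and a quotient $Q$ of $F^{e*}E$ with $\mu(Q)=q\lambda(E)$. Let $r=\rk Q$ and $\det Q=\OO(D)$. The surjection $F^{e*}E^{\otimes r}\to\OO(D)$ induces maps $E^{\otimes rm}\to F^e_*\OO(mD)$, whose images we call $E_m$.

Identify the generic fibres of the targets with $\kappa^{1/q}$, and choose $D$ in its class so that $1\in E_{1,\kappa}$. The spaces $E_{m,\kappa}=E_{1,\kappa}^{\cdot m}$ increase with $m$. For large $m$ they are thus equal to a field $\kappa'$ with $\kappa\subset\kappa'\subset\kappa^{1/q}$. Let $g\colon Y'\to Y$ be the normalisation in $\kappa'$ and $s$ its degree. The variety $Y'$ is not uniruled. Lemma~\ref{lem:psef}, applied to a normal compactification and a constant $\rho$, shows that $\deg g_*K_{Y'}\geqslant0$.

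In codimension one, $E_m$ generates a fractional ideal $\OO(D')$ on $Y'$. The pull-back of $D'$ to the normalisation in $\kappa^{1/q}$ is at most $mD$. Hence $\deg(g_*D')/s\leqslant m\deg(D)/q=rm\lambda(E)$. Moreover $E_m$ is a subsheaf of full rank of $g_*\OO(D')$. Lemma~\ref{lem:tensor} and \eqref{eq:RR} now give
$$
\mu_{\min}(E)+(rm-1)\lambda(E)\ \leqslant\ \mu(E_m)\ \leqslant\ rm\lambda(E)+\tfrac12\deg K_Y ,
$$
which is (i).

For (ii), put $E'=F^e_*(E\otimes\omega_Y)$. Duality gives $E'^\vee\otimes\omega_Y=F^e_*(E^\vee)$. Let $G$ be the maximal destabilising subsheaf of this sheaf. There is a non-zero map $F^{e*}G\to E^\vee$, so $q\lambda(G)\leqslant-\mu_{\min}(E)$. By (i) for $G$,
$$
\mu_{\min}(E')=\deg K_Y-\mu(G)\geqslant\tfrac12\deg K_Y+\mu_{\min}(E)/q .
$$
It remains to apply (i) to $E'$.
\end{proof}

\section{Witt differentials on varieties of Fano type}

\subsection{Rational images}

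We can now prove the geometric main result.

\begin{theorem}\label{thm:uniruled}
Let $X$ be a variety of Fano type over an algebraically closed field $k$ of characteristic $p>0$. If $X\dashrightarrow Y$ is a dominant rational map and $\dim Y>0$, then $Y$ is uniruled.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:basechange} we may assume that $k$ is uncountable. Fix a klt pair $(X,\Delta)$ and $r>0$ such that $L=-r(K_X+\Delta)$ is ample and Cartier. Suppose that $Y$ is not uniruled.

This property passes to generically finite covers and to birational models. We may thus assume that $Y$ is normal and projective, and that $\kappa=k(Y)$ is algebraically closed in $K=k(X)$. Only finitely many prime divisors of $X$ have an image of codimension at least two in $Y$, and they induce divisorial valuations on $\kappa$. After blowing up $Y$, every prime divisor of $X$ therefore dominates $Y$ or a divisor of $Y$. Let $\Gamma$ be the normalisation of the graph, with projections $\pi\colon\Gamma\to X$ and $f\colon\Gamma\to Y$.

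\smallskip
\emph{Step 1. The degree function.} The map $\Gamma\to X\times Y$ is finite, so no curve is contracted by both $\pi$ and $f$. If a prime divisor $S\subset\Gamma$ with $A(S)>1$ dominated $Y$, then $Y$ would be uniruled by Theorem~\ref{thm:divisor}. Hence there is no such divisor.

Let $Y^\circ$ be the smooth locus of $Y$ minus the finitely many prime divisors which are not dominated by a divisor of $X$. Let $\Gamma^\circ$ be $f^{-1}(Y^\circ)$ minus the $\pi$-exceptional divisors which do not dominate $Y$. Then $\Gamma^\circ$ meets the strict transform of every prime divisor of $X$, and
\begin{equation}\label{eq:A1}
A(S)\leqslant1\qquad\text{for every prime divisor }S\subset\Gamma^\circ .
\end{equation}
For a divisor $P$ on $Y^\circ$, take its pull-back $f^*P$ to $\Gamma^\circ$ and put
$$
\deg P=\pi_*(f^*P)\cdot L^{\dim X-1}.
$$
This vanishes on principal divisors and is positive on non-zero effective ones. So Section~\ref{sec:slopes} applies to $Y^\circ$.

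Fix a canonical divisor $K_{Y^\circ}$ and a non-zero effective divisor $H$ on $Y^\circ$. All components of $f^*(K_{Y^\circ}+H)$ are divisors of $X$. We can therefore choose an effective Cartier divisor $B$ on $X$ with $\pi^*B\geqslant f^*(K_{Y^\circ}+H)$ on $\Gamma^\circ$.

\smallskip
\emph{Step 2. For a Cartier divisor $D$ on $\Gamma$, the sheaf $\E=f_*\OO_{\Gamma^\circ}(D)$ on $Y^\circ$ is coherent.} On a dense open set it agrees with the coherent sheaf $\E_0=f_*\OO_\Gamma(D)$. So it suffices to bound the poles of its sections, relative to $\E_0$, along each prime divisor $P\subset Y^\circ$.

Choose a prime divisor $S\subset\Gamma^\circ$ dominating $P$. Let $\widehat\OO$ be the completed local ring of $P$ and $\widehat\kappa$ its fraction field. The scheme $\Gamma\times_Y\Spec\widehat\OO$ is normal by excellence, and it is connected because $f_*\OO_\Gamma=\OO_Y$. Hence it is integral, and the order along $S$ defines a norm on the finite-dimensional $\widehat\kappa$-vector space $\E_\kappa\otimes\widehat\kappa$. This norm is bounded on the stalk of $\E$ at $P$. All norms over a complete field are equivalent, which gives the required bound.

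\smallskip
\emph{Step 3. A subspace reproduced by the Cartier operator.} Let $\F_q\subset\omega_K^{1-q}$ be the sheaf on $X$ of forms with divisor at least $(q-1)\Delta+B$. Write $q-1=rm+i$ with $0\leqslant i<r$. Then $\F_q=\F^{(i)}\otimes\OO(mL)$, where $\F^{(i)}\subset\omega_K^{-i}$ consists of the forms with divisor at least $i\Delta+B$. So $\F_q$ is globally generated for large $q$.

Let $V$ be a valuation ring of $K/k$, and let $\Spec R\subset X$ be a neighbourhood of its centre on which $\OO(r(K_X+\Delta))$ has a generator $\theta$. Choose non-zero sections $\eta_i$ of the sheaves $\F^{(i)}$ over $\Spec R$. Then $\eta_i^r\theta^i\in R$. Choose $0\neq g\in R$ divisible by all these elements, such that $R_g$ is smooth and $\theta$ is regular on $\Spec R_g$.

As the pair is klt, there is $N$ such that $\theta^N/g^2$ satisfies the hypothesis of Proposition~\ref{prop:val}(i). Taking $\eps=1$, we obtain a $p$-basis $y$ with
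\begin{equation}\label{eq:slack}
N\,v\big(\theta/(\dlog y)^r\big)\geqslant v(g).
\end{equation}
Put $\sigma_q=\eta_i\theta^{-m}$, a section of $\F_q$ over $\Spec R$, and $c_q=(\dlog y)^{1-q}/\sigma_q\in K$. Then
$$
C^e(c_q\sigma_q)=1\qquad\text{and}\qquad c_q^r=\big(\theta/(\dlog y)^r\big)^{q-1}\big/\big(\eta_i^r\theta^i\big).
$$
For $q>N$ the element $c_q$ therefore lies in every valuation ring which contains $R$ and satisfies \eqref{eq:slack}. These rings form an open neighbourhood of $V$, and finitely many such neighbourhoods cover the space of valuation rings.

Fix a large $q$ which works for all of them, and put $\Phi=H^0(X,\F_q)$. Let $T$ be a projective model of $K/\kappa$ which dominates the generic fibre of $f$, and on which the finitely many functions $c_q$ define morphisms to $\PP^1$. Every point of $T$ is the centre of a valuation. At that point one of the $c_q$ is thus regular, while the corresponding $\sigma_q$ lies in $\Phi\,\OO_T$. Hence $\OO_T\subset C^e(\Phi\,\OO_T)$. Lemma~\ref{lem:serre}, applied to the $\kappa$-span of $\Phi$, yields a finite-dimensional $\kappa$-subspace $0\neq U\subset K$ with
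\begin{equation}\label{eq:U}
U\subset C^e(\Phi\cdot U^{\cdot q}).
\end{equation}

\smallskip
\emph{Step 4. The contradiction.} Choose $D$ in Step~2 such that $U\subset\E_\kappa$. For $\sigma\in\Phi$ and a local generator $\theta$, the function $\sigma^r\theta^{q-1}$ is a local section of $\OO_X(-rB)$. By \eqref{eq:A1} we have $\ord_S\theta\leqslant0$ for the prime divisors $S$ of $\Gamma^\circ$. So the divisor of $\sigma$ on $\Gamma^\circ$ is at least $\pi^*B$. It follows that $c\mapsto C^e(\sigma c)$ maps $\OO_{\Gamma^\circ}(qD+\pi^*B)$ into $\OO_{\Gamma^\circ}(D)$.

Let $G\subset\E$ be a subsheaf with $U\subset G_\kappa$. For each $\sigma\in\Phi$, multiplication followed by this map gives an $\OO_{Y^\circ}$-linear morphism
$$
F^e_*\big(G^{\otimes q}\otimes\omega_{Y^\circ}(H)\big)\longrightarrow F^e_*f_*\OO_{\Gamma^\circ}(qD+\pi^*B)\longrightarrow\E .
$$
Let $G'$ be the sum of the images. By \eqref{eq:U} we have $U\subset G'_\kappa$. Proposition~\ref{prop:positive}(ii) and Lemma~\ref{lem:tensor} give
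$$
\lambda(G')\geqslant\frac{\mu_{\min}(G^{\otimes q})+\deg H}{q}\geqslant\lambda(G)+\frac{\deg H}q .
$$
Starting from $G=\E$ and iterating, we find non-zero subsheaves of $\E$ with arbitrarily large $\lambda$. This is impossible, since $\lambda(G)\leqslant\mu_{\max}(\E)$.
\end{proof}

\subsection{Vanishing and rational points}

We first pass from uniruledness to zero-cycles.

\begin{lemma}\label{lem:chow}
Let $k$ be algebraically closed and uncountable. Let $X$ be a normal projective variety such that every positive-dimensional variety dominated by $X$ is uniruled. Then $\CH_0(\widetilde X)_{\QQ}=\QQ$ for every quasi-resolution $\widetilde X\to X$.
\end{lemma}

\begin{proof}
The hypothesis passes to $\widetilde X$, because $k(Y)\subset k(\widetilde X)$ implies $k(Y)^q\subset k(X)$ for large $q$. We use induction on $\dim X$ and may assume $\dim X>0$. Let $f\colon\widetilde X\dashrightarrow Y$ be the maximal rationally chain connected fibration \cite[IV.5.2]{Kol96}, with $Y$ normal and projective. Its general fibres are proper and rationally chain connected, and $\dim Y<\dim X$ since $\widetilde X$ is uniruled. Let $Y_1/G\to Y$ be a quasi-resolution. By induction and \cite[Ex.~1.7.6]{Ful98},
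$$
\CH_0(Y_1)_{\QQ}^G=\CH_0(Y_1/G)_{\QQ}=\QQ .
$$

Choose a subvariety of $\widetilde X$ which is generically finite of some degree $m$ over $Y$. Its pull-back to $Y_1$ over a dense open subset of $Y$ defines a correspondence. As $Y_1$ is smooth, we obtain a map $\CH_0(Y_1)\to\CH_0(\widetilde X)$. It sends a point above a general $y\in Y$ to $m[x]$, for any $x\in f^{-1}(y)$. Summing over $G$-orbits, we see that all general points of $\widetilde X$ have the same class in $\CH_0(\widetilde X)_{\QQ}$. These points generate the group.
\end{proof}

The passage from zero-cycles to slopes is the argument of Bloch--Srinivas \cite{BS83} and Esnault \cite{Esn03}.

\begin{theorem}\label{thm:Witt}
Let $X$ be a normal, geometrically integral, projective variety over a perfect field $k$ of characteristic $p>0$. Assume that $X_{\bar k}$ is of Fano type, or more generally is dominated by a variety of Fano type. Then for every quasi-resolution $\widetilde X\to X$ and all $i>0$
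$$
H^i(\widetilde X,W\OO_{\QQ})=0\qquad\text{and}\qquad W\Omega^i_{\QQ,\h}(\widetilde X)=W\Omega^i_{\QQ,\h}(X)=0 .
$$
\end{theorem}

\begin{proof}
Write $\widetilde X=X_1/G$. We claim that for $i>0$ the slopes of $H^i_{\mathrm{cris}}(X_1)_{\QQ}^G$ lie in $[1,i-1]$. For this we may assume $k=\bar k$, replacing $X_1$ by a connected component and $G$ by its stabiliser.

Let $k'$ be an uncountable algebraically closed field containing $k(X_1)$. Lemma~\ref{lem:basechange}, Theorem~\ref{thm:uniruled} and Lemma~\ref{lem:chow} give $\CH_0(X_{1,k'})_{\QQ}^G=\QQ$. Apply this to the orbit of the generic point. We obtain a rational equivalence with $\QQ$-coefficients
$$
\sum\nolimits_{g\in G}[\text{graph of }g]=X_1\times z+\Xi ,
$$
where $z$ is a zero-cycle and $\Xi$ is supported on $D\times X_1$ for a divisor $D$.

Let $D'\to D$ be a smooth projective alteration. The left hand side acts on $H^i_{\mathrm{cris}}(X_1)_{\QQ}^G$ as $|G|$, and $X_1\times z$ acts as zero. The action of $\Xi$ factors through the Gysin map from $H^{i-2}_{\mathrm{cris}}(D')_{\QQ}(-1)$, whose slopes lie in $[1,i-1]$. This proves the claim.

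By \cite[II.3.5]{Ill79}, $H^j(X_1,W\Omega^n_{\QQ})$ is the part of $H^{n+j}_{\mathrm{cris}}(X_1)_{\QQ}$ with slopes in $[n,n+1)$. Hence
$$
H^i(\widetilde X,W\OO_{\QQ})=H^i(X_1,W\OO_{\QQ})^G=0\qquad\text{and}\qquad W\Omega^i_{\QQ}(X_1)^G=0 .
$$
Now let $(\omega_T)$ be an element of the limit \eqref{eq:h} for $X$ or for $\widetilde X$. The form $\omega_{X_1}$ is $G$-invariant, so it is zero. Every $T$ has a smooth projective alteration $T'\to T$ whose structure map factors through $X_1$, so $\omega_{T'}=0$. The pull-back $W\Omega^i_{\QQ}(T)\to W\Omega^i_{\QQ}(T')$ is injective, because its composite with the trace map \cite[Ch.~II]{Gro85} is multiplication by the degree. Thus $\omega_T=0$.
\end{proof}

\begin{corollary}\label{cor:points}
In the situation of Theorem~\ref{thm:Witt}, let $k$ be finite. Then $|\widetilde X(k)|\equiv1\bmod|k|$, and $X(k)\neq\varnothing$. If $X$ has $W\OO$-rational singularities in the sense of \cite{CR12}, then also $|X(k)|\equiv1\bmod|k|$.
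\end{corollary}

\begin{proof}
For a proper variety, $H^*(-,W\OO_{\QQ})$ is the part of rigid cohomology of slope less than $1$. It therefore determines the number of points modulo $|k|$ \cite[Thm.~1.1, Cor.~1.3]{BBE07}. This gives the congruence for $\widetilde X$, and a rational point of $\widetilde X$ maps to one of $X$. If $X$ has $W\OO$-rational singularities, then $H^i(X,W\OO_{\QQ})=H^i(\widetilde X,W\OO_{\QQ})$.
\end{proof}

\subsection{Some examples}

We close with three classes of varieties for which Definition~\ref{def:klt} is easily checked.

\begin{corollary}
Let $X$ be a normal, geometrically integral, projective variety over a finite field $k$. Then $X$ has a rational point in each of the following cases.
\begin{enumerate}
\item $X$ is smooth and $-K_X$ is nef and big.
\item There is a pair $(X,\Delta)$ with $-(K_X+\Delta)$ nef and big which has a log resolution on which all log discrepancies are positive.
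\item $X_{\bar k}$ is globally $F$-regular.
\end{enumerate}
\end{corollary}

\begin{proof}
In each case $X$ is of Fano type. For (i) and (ii) this was noted after Definition~\ref{def:klt}. In case (iii) there is a strongly $F$-regular pair $(X_{\bar k},\Delta)$ with $-(K_{X_{\bar k}}+\Delta)$ ample \cite[Thm.~4.3]{SS10}. It stays strongly $F$-regular, and hence log canonical \cite{HW02}, when a small multiple of an effective Cartier divisor is added to $\Delta$.
\end{proof}

\begin{remark}
We do not prove the congruence $|X(k)|\equiv1\bmod|k|$ for a singular variety of Fano type itself. By Corollary~\ref{cor:points}, all that is missing is the local statement that klt singularities are $W\OO$-rational. For threefolds and $p>5$ this is proved in \cite{GNT19}.
\end{remark}

\end{document}
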